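\documentclass{article}

\usepackage[leqno]{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\hs}{{\dot H^{s}}}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{step}{Step}

\numberwithin{equation}{section}

\title{Critical norm bounds and scattering for the non-elliptic NLS in dimensions $d\geq3$\footnote{2020 MSC number 35Q55}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Schr\"odinger equation with an indefinite Laplacian in dimension $d\geq3$ and nonlinearity $\pm|u|^pu$, $p$ even. We prove that every solution whose scale invariant Sobolev norm stays bounded is global and scatters, with an exponential space-time bound. The result holds for every indefinite signature and both signs, without symmetry.
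\end{abstract}

\section{Introduction}

This paper is concerned with large solutions of the non-elliptic, or hyperbolic, nonlinear Schr\"odinger equation
\begin{equation}\label{cp}
\left\{\begin{array}{l}
i\partial_tu+\cL u=\mu|u|^pu,\qquad (t,x)\in\R\times\R^d,\\[2mm]
u|_{t=0}=u_0\in\hs(\R^d),\qquad s=\frac d2-\frac2p,
\end{array}\right.
\end{equation}
where $\mu=\pm1$ and $\cL=\sum_{j\leq d_+}\partial_j^2-\sum_{j>d_+}\partial_j^2$ with $1\leq d_+\leq d-1$. The cubic equation in three dimensions is the standard model for short optical pulses in a medium with normal dispersion. The scaling $u\mapsto\lambda^{2/p}u(\lambda^2t,\lambda x)$ preserves the equation and the $\hs$ norm. The energy is indefinite, so it controls no Sobolev norm. We show that growth of the critical norm is the only possible obstruction to scattering.

\begin{thm}\label{main}
Let $d\geq3$, let $p\geq2$ be an even integer, and let $u$ be the solution of \eqref{cp}, with maximal forward interval of existence $[0,T_+)$. Assume that $\sup_{0\leq t<T_+}\|u(t)\|_\hs\leq A$ for some $A\geq2$. Then $T_+=+\infty$,
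\[
\|u\|_{L^{p(d+2)/2}([0,\infty)\times\R^d)}\leq\exp(CA^C),\qquad C=C(d,p),
\]
and there is $u_+\in\hs$ with $\|u(t)-e^{it\cL}u_+\|_\hs\to0$ as $t\to+\infty$.
\end{thm}

In particular, the critical norm is unbounded at any finite time singularity, and there are no breathers. We do not decide whether the hypothesis can fail, and we do not treat $d=2$.

For the elliptic defocusing equation the corresponding statement is known as the critical norm conjecture. It has been proved in many cases; see for instance \cite{CKSTT,KM,KV,M,MMZ}, and \cite{X} for a recent account. The Morawetz estimates used there are built on the weight $|x|$ and on the sign of the nonlinearity. They do not carry over to \eqref{cp}, which is focusing in some directions whatever $\mu$ is. For the elliptic focusing equation with $0<s\leq1$ the statement is false.

Our proof has two main ingredients. The first is an interaction Morawetz estimate on null hyperplanes of $\cL$, from which the nonlinearity disappears (Section 4). It is a variant of the bilinear virial identities of Planchon--Vega \cite{PV} and Colliander--Grillakis--Tzirakis \cite{CGT}, localized to high frequencies as in \cite{CKSTT}. The second is a rigidity theorem for $s\geq1$ (Section 5). There we apply the estimate after subtracting the free evolution of the low frequencies, so that the errors only couple the past of a fixed time to its future. The Gronwall argument across frequencies and the pairing of past and future go back to \cite{KV} and \cite{CKSTT}. The remaining case $(d,p)=(3,2)$ is completed with the subdivision method of Bourgain \cite{B}, in the form given by Tao \cite{T}.

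Let us finally recall earlier work on \eqref{cp}. Ghidaglia and Saut developed the Cauchy theory \cite{GS1} and ruled out localized travelling waves \cite{GS2}. Profile decompositions, a first step towards a large data theory, were obtained by Fanelli--Visciglia \cite{FV} and, in the plane, by Dodson--Marzuola--Pausader--Spirn \cite{DMPS}. The survey \cite{SW} contains further references. To our knowledge, no case of Theorem \ref{main} was previously known for large $A$.

\section{The Cauchy problem}

After an orthogonal change of variables we may assume that
\[
\cL=2\partial_1\partial_2+\sum_{j\geq3}\epsilon_j\partial_j^2,\qquad\epsilon_j=\pm1.
\]
We write $F(u)=\mu|u|^pu$. Note that $s=1/2$ if $(d,p)=(3,2)$, that $1\leq s<d/2$ in all other cases, and that $\hs\subset L^{dp/2}$.

The letters $K,M,N$ denote dyadic numbers. Fix a smooth radial function $0\leq\varphi\leq1$, equal to $1$ on $B_1$ and supported in $\overline{B_2}$. Let $P_{\leq M}$ be the multiplier $\varphi(\xi/M)$, and put $P_{>M}=1-P_{\leq M}$, $P_{(N,M]}=P_{\leq M}-P_{\leq N}$ and $g_M=P_Mg=P_{(M/2,M]}g$. Constants $C,c>0$, and those implicit in $\lesssim$, depend only on $d$ and $p$. We write
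\[
X\la Y\quad\text{if}\quad X\leq CA^CY .
\]
Throughout, $r=\frac{2d}{d-3}$ (so $r=\infty$ if $d=3$) and $r'=\frac{2d}{d+3}$.

The kernel of $e^{it\cL}$ has modulus $(4\pi|t|)^{-d/2}$. Hence the usual linear estimates hold.

\begin{lem}[\cite{GS1}, \cite{KT}]\label{lin}
Call $(a,b)$ admissible if $2\leq a\leq\infty$ and $\frac2a+\frac db=\frac d2$. If $(a,b)$ and $(\tilde a,\tilde b)$ are admissible and $i\partial_tv+\cL v=G$, then
\[
\|v\|_{L^a_tL^b_x}\lesssim\|v(t_0)\|_2+\|G\|_{L_t^{\tilde a'}L_x^{\tilde b'}}.
\]
Moreover, by the dispersive and Bernstein inequalities,
\begin{equation}\label{disp}
\|e^{it\cL}g_M\|_r\lesssim\min(M^3,|t|^{-3/2})\|g_M\|_{r'}.
\end{equation}
\end{lem}

For an interval $J$, let $S(J)=L^\gamma(J\times\R^d)$ with $\gamma=p(d+2)/2$, and let $W(J)=L^{2(d+2)/d}(J\times\R^d)$. If $(\gamma,b)$ is admissible, Sobolev's inequality gives $\|u\|_S\lesssim\|D^su\|_{L^\gamma_tL^b_x}$. Since $F$ is a polynomial, the fractional Leibniz rule gives
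\begin{equation}\label{leib}
\|D^\alpha F(u)\|_{L^{2(d+2)/(d+4)}_{t,x}}\leq C_\alpha\|u\|_S^p\|D^\alpha u\|_W,\qquad\alpha\geq0,
\end{equation}
and a similar bound for differences. These are the only facts used in the standard contraction argument (see \cite{CW} and \cite[Section 2]{KM}), which therefore yields the following.

\begin{thm}\label{local}
For $u_0\in\hs$, \eqref{cp} has a unique maximal solution such that $u\in C(J;\hs)\cap S(J)$ and $D^su\in W(J)$ for every compact subinterval $J$ of its lifespan. On such intervals it depends continuously on $u_0$ in these norms, and $H^\infty$ regularity is preserved. Furthermore:
\begin{itemize}
\item[i)] If $\|u\|_{S([0,T_+))}<\infty$, then $T_+=+\infty$ and $u$ scatters in $\hs$.
\item[ii)] There is $\delta_0=\delta_0(d,p)>0$ such that, if $\|u\|_{S(J)}\leq\delta_0$, $t_0\in J$ and $\alpha\in\{s,s+1\}$, then
$\|D^\alpha u\|_{W(J)}+\|D^\alpha u\|_{L^\infty_JL^2_x}\lesssim\|D^\alpha u(t_0)\|_2$.
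\end{itemize}
\end{thm}

By i) and approximation of the data, Theorem \ref{main} reduces to an a priori estimate.

\begin{pp}\label{apriori}
Let $I=[t_-,t_+]$ and let $u\in C(I;H^\infty)$ solve the equation in \eqref{cp}, with $\sup_I\|u(t)\|_\hs\leq A$ and $A\geq2$. Then $\|u\|_{S(I)}\leq\exp(CA^C)$.
\end{pp}

Until this proposition is proved, $u$, $I$ and $A$ are as in its statement.

\section{Concentration}

In this section we relate the $S$ norm to concentration, and give two ways of counting concentration points.

\begin{dfn}
For $g\in\hs$ let $a_M[g]=M^{-2/p}\|g_M\|_\infty$. Let $u^\pm(t)=e^{i(t-t_\pm)\cL}u(t_\pm)$, and set
\[
a_M(t)=a_M[u(t)],\qquad\ell_M(t)=M^{s-3/2}\|u^-_M(t)\|_r.
\]
\end{dfn}

These quantities are scale invariant. Bernstein's inequality gives
\begin{equation}\label{bern}
a_M[g]\lesssim M^{s-3/2}\|g_M\|_r\lesssim M^s\|g_M\|_2,
\end{equation}
so $a_M,\ell_M\lesssim A$.

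\begin{lem}\label{conc}
There is $\eta_0\ga1$ with the following property. If $J\subset I$ and $\|u\|_{S(J)}=\delta_0$, then $a_M(t)\geq\eta_0$ for some $t\in J$ and some $M$ with $M^2|J|\ga1$.
\end{lem}

\begin{proof}
By Bernstein's inequality,
\begin{equation}\label{low}
\|P_{\leq N}u\|_{S(J)}\lesssim A(N^2|J|)^{1/\gamma}.
\end{equation}
Hence $\|P_{>N}u\|_{S(J)}\geq\delta_0/2$ for some $N$ with $N^2|J|\ga1$. Let $a_*$ be the supremum of $a_M(t)$ over $t\in J$ and $M>N$, and let $\mathcal M$ be the Hardy--Littlewood maximal operator in $x$. Then
\[
|P_{>N}u|\lesssim\sum_M\min\big(M^{2/p}a_*,\,M^{-s}\mathcal MD^su\big)\lesssim a_*^{1-\frac4{dp}}(\mathcal MD^su)^{\frac4{dp}}.
\]
Take the $S(J)$ norm and use $\|D^su\|_{W(J)}\lesssim A$. This gives $a_*\ga1$.
\end{proof}

\begin{lem}\label{seeds}
Let $0<\varepsilon<1$. There are at most $C(A/\varepsilon)^5$ pairs $(M,j)$, $j\in\mathbb Z$, such that $\ell_M\geq\varepsilon$ somewhere in $[jM^{-2},(j+1)M^{-2}]$.
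\end{lem}

\begin{proof}
Lemma \ref{lin} with $a=4$ and Bernstein's inequality give $\|u^-_M\|_{L^4_tL^r_x}\lesssim M\|u_M(t_-)\|_2$. Therefore $\sum_MM^2\int_\R\ell_M^4\,dt\lesssim A^4$. Since $\ell_M$ is Lipschitz with constant $CAM^2$, each of our pairs contributes at least $c\varepsilon^5/A$ to this sum.
\end{proof}

The next lemma bounds the number of scales which can concentrate near a given time.

\begin{lem}\label{nested}
Let $t_*\in I$ and $B\geq A$. There are at most $CB^C$ values of $M$ for which some $t\in I$ satisfies $M^2|t-t_*|\leq B$ and $a_M(t)\geq1/B$.
\end{lem}

\begin{proof}
Let $c_N=N^s\|u_N(t_*)\|_2$, so that $\sum c_N^2\lesssim A^2$. It suffices to find, for each such $M$, an $N$ with $|\log(N/M)|\lesssim\log B$ and $c_N\gtrsim B^{-C}$. By scaling and translation, assume that $M=1$ and $|P_1u(t,0)|\geq1/(2B)$.

Let $m(R)$ be the supremum of $\int_{B_R}|u|^2$ over the times between $t$ and $t_*$. From $\|u\|_{dp/2}\lesssim A$ and the decay of the kernel of $P_1$ we get, for $R\geq1$,
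\begin{equation}\label{mR}
m(R)\lesssim A^2R^{2s},\qquad B^{-1}\lesssim m(R)^{1/2}+AR^{-1}.
\end{equation}
Let $\varphi_R=\varphi(\cdot/R)$. Local conservation of mass gives
\[
\Big|\frac d{dt}\int\varphi_R|u|^2\Big|\lesssim\|u\nabla\varphi_R\|_{\dot H^{1/2}}\|\varphi_{2R}u\|_{\dot H^{1/2}}\lesssim R^{-1}A^{1/s}m(4R)^{1-\frac1{2s}}.
\]
Here we interpolated between $L^2$ and $\hs$, and used that multiplication by a dilated bump function is uniformly bounded on $\hs$, as $s<d/2$. So, for $R\geq CB^6$,
\[
m(R)\leq\int_{B_{2R}}|u(t_*)|^2+R^{-1/2}\big(1+m(4R)\big).
\]
Iterate this $k=\lceil4s\rceil+1$ times and use \eqref{mR}. We obtain
\[
B^{-2}\lesssim\int_{B_{4^kR}}|u(t_*)|^2+A^2R^{-1/2}.
\]
With $R=CB^8$ the last term is absorbed. Estimating low frequencies in $L^\infty$ and high frequencies in $L^2$, we find
\[
B^{-1}\lesssim R^{d/2}\sum_N\min(N,N^{-1})^{1/p}c_N.
\]
Thus $\min(N,N^{-1})^{1/(2p)}c_N\gtrsim B^{-C}$ for some $N$. Since $c_N\lesssim B$, this $N$ has the required properties.
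\end{proof}

\section{A Morawetz estimate on null hyperplanes}

Given $J=[t_0,t_1]\subset I$ and $K\leq K_1$, we write $u=y+v$ on $J$, where
\begin{equation}\label{split}
z(t)=e^{i(t-t_0)\cL}P_{(K,K_1]}u(t_0),\qquad y=P_{\leq K}u+z,\qquad v=P_{>K}u-z.
\end{equation}
Let $e=F(y)-P_{\leq K}F(u)$ and $m=\sup_J\|v(t)\|_2^2$. For $j=0,1$, put
\[
\cE_j=\int_J\int_{\R^d}\Big(|\partial_2^jy|\,|v|^2(|y|+|v|)^{p-1}+|v|\,|\partial_2^je|\Big)dx\,dt.
\]

\begin{pp}\label{mor}
We have
\begin{gather}
m\lesssim A^2K_1^{-2s}+\cE_0,\label{mass}\\
\int_J\sup_{M\geq4K_1}M^{3-4s}a_M(t)^4\,dt\la m^{1-\frac1{2s}}(m+\cE_0)+m\,\cE_1.\label{mora}
\end{gather}
\end{pp}

\begin{proof}
The function $v$ solves
\[
i\partial_tv+\cL v=G:=F(y+v)-F(y)+e,\qquad v(t_0)=P_{>K_1}u(t_0).
\]
Write $x'=(x_2,\dots,x_d)$ and $x''=(x_3,\dots,x_d)$. Define functions of $(t,x_1)$ by
\[
\rho=\int|v|^2dx',\qquad P=\int\operatorname{Im}(\bar v\,\partial_2v)\,dx',\qquad Q=\int|\partial_2v|^2dx'.
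\]
The Fourier transform $\hat v$ in $x'$ satisfies $(\partial_t+2\xi_2\partial_1)|\hat v|^2=2\operatorname{Im}(\bar{\hat v}\hat G)$. Integrating against $1$ and $\xi_2$, we get
\begin{align*}
\partial_t\rho+2\partial_1P&=e_0:=2\int\operatorname{Im}(\bar vG)\,dx',\\
\partial_tP+2\partial_1Q&=e_1:=2\int\operatorname{Re}(G\,\partial_2\bar v)\,dx'.
\end{align*}

We claim that $\|e_j\|_{L^1(J\times\R)}\lesssim\cE_j$. For $j=0$ this holds because $\bar vF(v)$ is real and $|F(y+v)-F(y)-F(v)|\lesssim|y||v|(|y|+|v|)^{p-1}$. For $j=1$, consider
\[
H(y,v)=\frac\mu{p+2}\big(|y+v|^{p+2}-|y|^{p+2}\big)-\operatorname{Re}(F(y)\bar v).
\]
This is a homogeneous polynomial of degree $p+2$ which vanishes to second order at $v=0$. Therefore
\[
\operatorname{Re}\big((F(y+v)-F(y))\partial_2\bar v\big)=\partial_2\big(H(y,v)\big)+O\big(|\partial_2y||v|^2(|y|+|v|)^{p-1}\big).
\]
The first term on the right has zero integral in $x'$; this is why the sign $\mu$ plays no role. In the term $e\,\partial_2\bar v$ we integrate by parts in $x_2$. The claim follows, and so does \eqref{mass}.

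Now let $Z(t)=\iint\operatorname{sgn}(\alpha-\beta)P(t,\alpha)\rho(t,\beta)\,d\alpha\,d\beta$. By Plancherel's theorem and interpolation,
\[
\|P(t)\|_{L^1}\leq\|v(t)\|_{\dot H^{1/2}}^2\la m^{1-\frac1{2s}}.
\]
Moreover $|Z|\leq m\|P\|_{L^1}$ and
\[
Z'=4\int(\rho Q-P^2)\,dx_1+O\big(\|P\|_{L^1}\|e_0\|_{L^1}+m\|e_1\|_{L^1}\big).
\]
So $\int_J\int(\rho Q-P^2)\,dx_1dt$ is bounded as in \eqref{mora}.

It remains to bound this integral from below. Where $\rho>0$, put $\theta=P/\rho$, so that $\rho Q-P^2=\rho\int|\partial_2v-i\theta v|^2dx'$. Since $\theta$ is real,
\[
\sup_{x_2}|v|^2\leq\frac12\int\big|\partial_2|v|^2\big|\,dx_2\leq\int|v|\,|\partial_2v-i\theta v|\,dx_2.
\]
Integrating in $x''$ and using Cauchy--Schwarz, we obtain
\[
\|v\|_{L^4_{x_1}L^2_{x''}L^\infty_{x_2}}^4\leq\int(\rho Q-P^2)\,dx_1.
\]
The kernel of $P_M$ has norm $CM^{d/2-3/4}$ in $L^{4/3}_{x_1}L^2_{x''}L^1_{x_2}$. By H\"older's inequality, the left side therefore controls $\sup_MM^{3-4s}a_M[v]^4$. Finally, $v_M=u_M$ for $M\geq4K_1$.
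\end{proof}

\section{Rigidity theorem}

In this section $s\geq1$. We prove that concentration at a given time and frequency must be preceded by concentration of the linear wave $u^-$, or by concentration of $u$ at a lower frequency. For $\Lambda\geq2$, let
\[
\cB_\Lambda=\{(t,M):\ t\in I\cap[-\Lambda^2,0],\ \Lambda^{-1}\leq M\leq\Lambda\}.
\]

\begin{thm}\label{rigid}
There are $\eta_1\ga1$ and $c=c(d,p)>0$ with the following property. Assume that $t_+=0$ and that
\begin{itemize}
\item[i)] $\ell_M(t)\leq\Lambda^{-1}$ for all $(t,M)\in\cB_\Lambda$;
\item[ii)] $a_M(t)\leq\eta_1$ for all $(t,M)\in\cB_\Lambda$ with $M<1$.
\end{itemize}
Then $a_1(0)\la\Lambda^{-c}$.
\end{thm}

We will use the exponents
\[
\sigma=s-\tfrac12\geq\tfrac12,\qquad\sigma_1=\sigma-\tfrac1{16},\qquad\nu=\sigma/\sigma_1\in(1,\tfrac87],\qquad q=(p+1)r'.
\]
For a nonnegative sequence, write $[x_N]_*=\big(\sum_Nx_N^{1/(p+1)}\big)^{p+1}$. Since $\frac54\sigma_1>\sigma$, summing two geometric series gives
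\begin{equation}\label{geom}
\big[N^{-\sigma}\min(1,N^{\sigma_1}h)^{5/4}\big]_*\lesssim h^\nu\qquad\text{for all }h\geq0.
\end{equation}

\begin{lem}\label{prod}
If $\|g\|_\hs\lesssim A$, then, with $w(x)=\min(x^\sigma,x^{-1/2})$,
\begin{align}
\|g\|_q^{p+1}&\la\big[N^{-\sigma}a_N[g]^{5/4}\big]_*,\label{Lq}\\
M^\sigma\|P_MF(g)\|_{r'}&\la\big[w(M/N)a_N[g]^{5/4}\big]_*.\label{FM}
\end{align}
\end{lem}

\begin{proof}
Interpolation between $L^2$ and $L^\infty$ gives
\[
\|g_N\|_q^{p+1}\la N^{-\sigma}a_N[g]^{p-3/d},\qquad\|g_N\|_{2dp/3}^p\la N^{1/2}a_N[g]^{p-3/d}.
\]
Because $(d,p)\neq(3,2)$, we have $p-3/d\geq5/4$. As $a_N[g]\lesssim A$, this exponent may be replaced by $5/4$, and \eqref{Lq} follows. Next, $P_MF(P_{\leq cM}g)=0$ for a small dyadic constant $c$. Since $\frac1{r'}=\frac12+\frac3{2d}$,
\[
\|P_MF(g)\|_{r'}\lesssim\|P_{>cM}g\|_q^{p+1}+\|P_{>cM}g\|_2\|P_{\leq cM}g\|_{2dp/3}^p.
\]
Using $\|P_{>cM}g\|_2\lesssim AM^{-\sigma-1/2}$ and $\ell^{1/(p+1)}\subset\ell^{1/p}$, we get \eqref{FM}.
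\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
We will choose large integers $C_0$, $C_1$ and $k$, in this order, depending only on $d$ and $p$. Let $T$ be the largest power of $2$ with $T^{(2C_1)^{k+1}}\leq\Lambda$. We may assume that $T\geq CA^C$ for a large $C$, since otherwise the conclusion follows from $a_1(0)\lesssim A$. Define
\begin{gather*}
h_0(t)=\sup_{M\geq1}M^{3/4-s}a_M(t),\\
\Theta(R)=1+\sup\Big\{\int_Jh_0^4\,dt:\ J\subset I\cap[-R,0]\text{ an interval},\ |J|\leq T\Big\}.
\end{gather*}
Trivially $\Theta(R)\la T$. We will first improve this bound by means of \eqref{mora}, and then conclude with \eqref{mass}.

In Steps 1 to 3 we fix a dyadic $R\geq T$ such that $\Lambda':=R^{C_1}\leq\Lambda$, and we write $\Theta'=\Theta(R^{2C_1})$. Hypotheses i) and ii) remain true with $\Lambda'$ in place of $\Lambda$. The influence of the complement of $\cB_{\Lambda'}$ will be absorbed by
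\[
\psi_M(t)=(\Lambda')^{-1/16}\big(M^{1/8}+M^{-1/8}+|t|^{1/16}\big).
\]
Let $\omega_M(t)=M^2(1+M^2|t|)^{-3/2}$ and, for $t\in I$,
\[
b_M(t)=\ell_M(t)+\int_{t_-}^t\omega_M(t-t')\,M^\sigma\|P_MF(u(t'))\|_{r'}\,dt'.
\]
By \eqref{FM}, $b_M\la1$. By Duhamel's formula, \eqref{disp} and \eqref{bern},
\begin{equation}\label{ab}
a_M\big[e^{i(t-t_0)\cL}u(t_0)\big]\lesssim b_M(t)\qquad\text{for }t_-\leq t_0\leq t\leq0.
\end{equation}

\begin{step}
There is a function $h$ on $\R$ such that
\begin{equation}\label{h}
0\leq h\lesssim A,\qquad\sup_{|J|=T}\int_Jh^4\,dt\lesssim\Theta',\qquad b_M\la\psi_M+M^{\sigma_1}h\ \text{ on }I.
\end{equation}
\end{step}

Extend $a_M$ and $b_M$ by zero outside $I$. For a sequence $g=(g^M)$ of nonnegative functions on $\R$, set
\[
(\cK g)^M=\omega_M*\sum_N\tilde w(M/N)g^N,\qquad\tilde w(x)=\min(x^{\sigma-1/32},x^{-1/4}).
\]
This operator has three elementary properties. It is bounded for the supremum norm in $(t,M)$. It satisfies $\cK\psi\lesssim\psi$, because $\sum_N\tilde w(M/N)N^{\pm1/8}\lesssim M^{\pm1/8}$ and $\omega_M*|t|^{1/16}\lesssim|t|^{1/16}+M^{-1/8}$. Finally, since $0<\sigma_1<\sigma-1/32$,
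\begin{equation}\label{schur}
\sum_MM^{-\sigma_1}\|(\cK g)^M\|\lesssim\sum_NN^{-\sigma_1}\|g^N\|,
\end{equation}
where $\|\cdot\|$ is either of the translation invariant norms $\|\cdot\|_{L^\infty(\R)}$ and $\sup_{|J|=T}\|\cdot\|_{L^4(J)}$.

Let $\beta^N(t)=a_N(t)$ if $(t,N)\in\cB_{\Lambda'}$ and $N\geq1$, and let $\beta^N(t)=0$ otherwise. If $t\in I$ and $(t,N)\notin\cB_{\Lambda'}$, then $\psi_N(t)\geq(\Lambda')^{1/16}$, which exceeds $a_N(t)$ and $\ell_N(t)$. With i), ii) and \eqref{ab}, this gives, for all $t\in I$ and all $N$,
\[
\ell_N\leq\psi_N,\qquad a_N^{5/4}\lesssim A^{1/4}(\psi_N+\beta^N)+\eta_1^{1/4}b_N.
\]
Also $[w(M/N)x_N]_*\lesssim\sum_N\tilde w(M/N)x_N$. Hence \eqref{FM} yields
\[
b\leq CA^C(\psi+\cK\beta)+\lambda\cK b,\qquad\lambda=CA^C\eta_1^{1/4}.
\]
Choose $\eta_1\ga1$ so that $\lambda$ is a small constant compared with the three bounds for $\cK$. Since $b$ is bounded, iteration gives $b\la\psi+g$, where $g=\sum_{j\geq0}\lambda^j\cK^{j+1}\beta$. Put $h=\sum_MM^{-\sigma_1}g^M$. For $N\geq1$ we have
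\[
N^{-\sigma_1}\beta^N\leq N^{-3/16}\,h_0\,\mathbf 1_{I\cap[-(\Lambda')^2,0]},
\]
so \eqref{schur} gives \eqref{h}.

\begin{step}
Let $J=[t_0,t_1]\subset I\cap[-R,0]$ with $|J|\leq T$. Use the decomposition \eqref{split} with $K=T^{-3}$ and any $K_1\in[K,T]$. Put $f=h^\nu$ and
\[
\zeta(t)=\int_{t_-}^{t_0}\min\big(K_1^3,(t-t')^{-3/2}\big)f(t')\,dt',\qquad\cD=\int_J\zeta f\,dt.
\]
Then
\begin{gather}
\|z(t)\|_r\la T^{-3}+\zeta(t)\log T\qquad(t\in J),\label{zr}\\
m+\cE_0+K_1^{-1}\cE_1\la K_1^{-2s}+T^{-2}+\cD\log T.\label{err}
\end{gather}
\end{step}

Let $K_0=R^{-C_0}$, and split $y=y^\flat+y^\sharp$, with $y^\flat=P_{\leq K_0}u$ and $y^\sharp=P_{(K_0,K]}u+z$. By \eqref{ab} and Step 1,
\begin{equation}\label{env}
a_N[g(t)]^{5/4}\la\min(1,N^{\sigma_1}h(t))^{5/4}+\psi_N(t).
\end{equation}
This holds for $g=u$ on $I$, and for $g=v$ and $g=y^\sharp$ on $J$. The last two functions have no frequencies below $K_0$. So \eqref{Lq} and \eqref{geom} give, if $C_1$ is large compared with $C_0$,
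\begin{equation}\label{vq}
\|v(t)\|_q^{p+1}+\|y^\sharp(t)\|_q^{p+1}\la f(t)+R^{-10},\qquad t\in J.
\end{equation}
In the same way, \eqref{FM}, \eqref{env} and $[w(M/N)\psi_N]_*\lesssim\psi_M$ give
\[
\|P_MF(u(t'))\|_{r'}\la f(t')+M^{-\sigma}\psi_M(t'),\qquad t'\in I.
\]
Insert this in Duhamel's formula. For $t\in J$ and $t_-\leq t''\leq t$,
\[
\|e^{i(t-t'')\cL}u_M(t'')\|_r\la M^{1-\sigma}\psi_M(t)+\int_{t_-}^{t''}\min\big(M^3,(t-t')^{-3/2}\big)f(t')\,dt'.
\]
If $K_0\leq M\leq T$ and $C_1$ is large, the first term is at most $R^{-10}$. For $K_0<M\leq K$ we take $t''=t$, and the integral is $\la M$ since $f\la1$. For the $O(\log T)$ values $K<M\leq K_1$ we take $t''=t_0$. Summing, we obtain \eqref{zr} and
\begin{equation}\label{yr}
\|y^\sharp(t)\|_r+K_1^{-1}\|\nabla y^\sharp(t)\|_r\la T^{-3}+\zeta(t)\log T.
\end{equation}

We now estimate $\cE_0+K_1^{-1}\cE_1$. We write
\[
e=P_{>K}F(y^\sharp)+P_{>K}\big(F(y)-F(y^\sharp)\big)-P_{\leq K}\big(F(u)-F(y)\big)=:e^{(1)}+e^{(2)}+e^{(3)}.
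\]
Each $e^{(i)}$ has frequencies $O(K_1)$, so $\partial_2$ costs a factor $O(K_1)$ in any Lebesgue norm. There are three kinds of terms.

\emph{Main terms.} These are the contribution of $e^{(1)}$, and the first term of $\cE_j$ with $y$ replaced by $y^\sharp$. Since $\frac1r+\frac{p+1}q=1$ and $\zeta\la K_1\leq T$, the bounds \eqref{vq} and \eqref{yr} show that they are at most
\[
C\int_J\|y^\sharp\|_r\big(\|v\|_q+\|y^\sharp\|_q\big)^{p+1}dt\la T^{-2}+\cD\log T.
\]

\emph{Terms containing $y^\flat$.} We have $\|y^\flat\|_{W^{1,\infty}}\lesssim AK_0^{2/p}$ and $\|y^\sharp\|_{W^{1,\infty}}\lesssim AT^2$. Also $\|v\|_n\lesssim AT^{3s}$ for $2\leq n\leq p+1$, since $p+1\leq dp/2$. So the rest of the first term of $\cE_j$ is $\la K_0^{2/p}T^C$, with $C$ independent of $C_0$. In $e^{(2)}$, write $y^\sharp=P_{\leq cK}y^\sharp+P_{>cK}y^\sharp$ and expand. Up to conjugation, every monomial contains a factor $y^\flat$, and those not annihilated by $P_{>K}$ also contain a factor $P_{>cK}y^\sharp$. We put that factor in $L^2$ and the others in $L^\infty$, and get $\|e^{(2)}\|_2\la K_0^{2/p}T^C$. We fix $C_0$ so large that the contribution of all such terms is $\la T^{-2}$.

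\emph{The term $e^{(3)}$.} Here $|F(u)-F(y)|\lesssim|v|(|v|+|y^\sharp|)^p+|v||y^\flat|^p$. The second summand has $L^2$ norm $\la K_0^{2/p}T^C$ and is treated as above. The first is $\la1$ in $L^{r'}$ by \eqref{vq}, and $P_{\leq K}$ maps $L^{r'}$ to $L^2$ with norm $CK^{3/2}$. Its contribution is $\la TK^{3/2}m^{1/2}\leq T^{-3}m^{1/2}$.

Altogether,
\[
\cE_0+K_1^{-1}\cE_1\la T^{-2}+\cD\log T+T^{-3}m^{1/2}.
\]
Combining this with \eqref{mass} and Young's inequality gives \eqref{err}.

\begin{step}
We have
\begin{equation}\label{improve}
\Theta(R)\la(\log T)^4\,\Theta(R^{2C_1})^{1-\frac1{4s}}.
\end{equation}
\end{step}

Let $J$ be as in Step 2, and put $\bar f(\tau)=\tau^{-1}\int_{|t-t_0|\leq\tau}f\,dt$. Decompose the double integral $\cD$ according to the dyadic size $\tau$ of $t-t'$. Since $t'\leq t_0\leq t\leq t_0+T$, we obtain, for any $K_1$,
\begin{equation}\label{D}
\cD\lesssim\sum_{\tau\leq T}\tau^{1/2}\bar f(\tau)^2+\sum_{\tau>T}T\tau^{-1/2}\bar f(T)\bar f(\tau).
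\end{equation}
By \eqref{h} and H\"older's inequality,
\begin{equation}\label{fbar}
\bar f(\tau)\la1,\qquad\bar f(\tau)\lesssim\big(\Theta'/\min(\tau,T)\big)^{\nu/4}.
\end{equation}
As $\nu>1$, these imply $\bar f(\tau)\la(\Theta'/\min(\tau,T))^{1/4}$. Using this for $\tau\geq1$, and $\bar f\la1$ for $\tau<1$, we get $\cD\la(\Theta')^{1/2}\log T$.

Now take for $K_1$ the largest dyadic number not exceeding $\frac14(\Theta')^{-1/(4s)}$. It lies in $[K,\frac14]$, because $1\leq\Theta'\leq T^2$. The right side of \eqref{err} is then $\la Y:=(\Theta')^{1/2}(\log T)^2$. By \eqref{mora},
\[
\int_Jh_0^4\,dt\la Y^{2-\frac1{2s}}+K_1Y^2\la(\log T)^4(\Theta')^{1-\frac1{4s}}.
\]
Taking the supremum over $J$ proves \eqref{improve}.

\begin{step}
We have $a_1(0)\la T^{-c}$.
\end{step}

Fix $\varepsilon>0$ with $(1-\varepsilon)\nu>1$, and fix $k$ with $(1-\frac1{4s})^k<\varepsilon$. Apply \eqref{improve} with $R=T^{(2C_1)^j}$ for $j=k,\dots,1$, starting from the trivial bound $\Theta\la T$. This gives $\Theta(T^{2C_1})\la T^\varepsilon$.

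We now use Steps 1 and 2 with $R=T$, so that $\Theta'\la T^\varepsilon$. We take $K_1=T$ and $J=[t_0,0]$, where $t_0$ is chosen as follows. If $t_-\geq-T$, let $t_0=t_-$; then $\zeta=0$ and $\cD=0$. If $t_-<-T$, apply the weak type maximal inequality to $h^4\mathbf 1_{[-2T,T]}$. It provides $t_0\in[-T,-T/2]$ such that
\[
\frac1\tau\int_{|t-t_0|\leq\tau}h^4\,dt\lesssim\frac{\Theta'}T\qquad\text{for all }0<\tau\leq T.
\]
Together with \eqref{fbar}, this gives $\bar f(\tau)\lesssim(\Theta'/T)^{\nu/4}$ for every $\tau$. By \eqref{D},
\[
\cD\lesssim T^{1/2}(\Theta'/T)^{\nu/2}\la T^{(1-(1-\varepsilon)\nu)/2},
\]
and the exponent is negative. Moreover $\zeta(0)\la T^{-1/2}$, because $t_0\leq-T/2$.

In both cases, \eqref{zr} and \eqref{err} give $\|v(0)\|_2+\|z(0)\|_r\la T^{-c}$. Since $P_1u=P_1v+P_1z$, Step 4 follows from \eqref{bern}. As $T$ is comparable to a fixed power of $\Lambda$, the theorem is proved.
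\end{proof}

\section{End of the proof of Theorem \ref{main} and consequences}

\begin{proof}[Proof of Proposition \ref{apriori} when $s\geq1$]
Let $\eta=\min(\eta_0,\eta_1)$. Fix $\Lambda\la1$, with $\Lambda\geq A+1/\eta$, so large that the conclusion of Theorem \ref{rigid} implies $a_1(0)<\eta$. For $t\in I$, call $(t,M)$ \emph{active} if $a_M(t)\geq\eta$, and a \emph{source} if $\ell_M(t)>1/\Lambda$.

Let $(t,M)$ be active. Apply Theorem \ref{rigid} to the restriction of $u$ to $[t_-,t]$, translated and rescaled. We find $(t',M')$, with $0\leq t-t'\leq\Lambda^2M^{-2}$ and $\Lambda^{-1}\leq M'/M\leq\Lambda$, which is either a source, or is active and has $M'\leq M/2$.

As long as the second case occurs we repeat the argument. This produces active points $(t_n,M_n)$, with $(t_0,M_0)=(t,M)$ and
\[
0\leq t-t_n\leq\Lambda^2\sum_{i<n}M_i^{-2}\leq\Lambda^2M_n^{-2}.
\]
By Lemma \ref{nested} with $t_*=t$ and $B=\Lambda^2$, the process stops after $\la1$ steps. Hence every active $(t,M)$ has a source $(t',M')$ with
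\begin{equation}\label{source}
M\leq XM',\qquad|t-t'|\leq2\Lambda^4(M')^{-2},\qquad X=\exp(CA^C).
\end{equation}

Now divide $I$ into consecutive intervals $I_j$ with $\|u\|_{S(I_j)}=\delta_0$, except that the last one may have smaller norm. By Lemma \ref{conc}, each of the others contains an active point $(t,M)$ with $|I_j|\ga M^{-2}$. Its source determines one of the $\la1$ pairs of Lemma \ref{seeds}, with $\varepsilon=1/\Lambda$. By \eqref{source}, the intervals attached to a pair of frequency $M'$ have length $\ga(XM')^{-2}$, and they all meet a fixed interval of length $\la(M')^{-2}$. So there are $\la X^2$ intervals in all, which proves the proposition.
\end{proof}

\begin{proof}[Proof of Proposition \ref{apriori} when $(d,p)=(3,2)$]
We follow the scheme of \cite{B,T}. Here $s=1/2$ and $\gamma=5$. Let $c_0$ be a small constant and $\delta=c_0/A$. Divide $I$ into consecutive intervals $I_j$ with $\|u\|_{S(I_j)}=\delta$, except that the last one may have smaller norm. Call $I_j$ \emph{exceptional} if it is the last one, or if $\|u^\pm\|_{S(I_j)}>c_0\delta$ for one of the signs. By Lemma \ref{lin}, there are $\la1$ exceptional intervals.

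Let $I_j=[\alpha,\beta]$ be non-exceptional. One of its halves $I'$ has $\|u\|_{S(I')}\geq\delta/2$. We assume that it is the right half; otherwise we reverse time and use $u^+$. Write
\[
u(t)=u^-(t)+U(t)-i\int_\alpha^te^{i(t-t')\cL}F(u)\,dt',\qquad U(t)=-i\int_{t_-}^\alpha e^{i(t-t')\cL}F(u)\,dt'.
\]
By \eqref{leib} and Theorem \ref{local}, the integral from $\alpha$ to $t$ is $O(A\delta^2)=O(c_0\delta)$ in $S(I_j)$. Since $\|F(u)\|_1\lesssim A^3$, the dispersive estimate gives $|U|\lesssim A^3|I_j|^{-1/2}$ on $I'\times\R^3$. As $U=e^{i(t-\alpha)\cL}u(\alpha)-u^-$, we also have $\|P_{>N}U\|_{L^{10/3}_{t,x}}\lesssim AN^{-1/2}$. By interpolation,
\[
\|P_{>N}u\|_{S(I')}\lesssim c_0\delta+A^{5/3}(N^2|I_j|)^{-1/6}.
\]
Combine this with \eqref{low}. We find $B\la1$, independent of $j$, and
\[
B^{-1}|I_j|^{-1/2}\leq N_1<N_2\leq B|I_j|^{-1/2},
\]
such that $g=P_{(N_1,N_2]}u$ satisfies $\|g\|_{S(I_j)}\geq\delta/4$. Now $\|g\|_5^5\lesssim A^3\|g\|_\infty^2$ and $\|g\|_\infty\leq2N_2\max_{N_1<M\leq N_2}a_M$. Hence
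\begin{equation}\label{bubble}
\frac1{|I_j|}\int_{I_j}\max_{N_1<M\leq N_2}a_M(t)^2\,dt\ga1.
\end{equation}

Call a union $J$ of consecutive non-exceptional intervals a \emph{block}. Apply Proposition \ref{mor} on a block $J$, taking for $K=K_1$ the largest dyadic number not exceeding $(4B)^{-1}|J|^{-1/2}$. Then $y=P_{\leq K}u$, and Bernstein's inequality gives $\|y\|_\infty\lesssim AK$ and $\|e\|_{3/2}\lesssim A^3K$. As $\|y\|_3+\|v\|_3\lesssim A$, we have $\cE_0\la K|J|$ and $\cE_1\la K^2|J|\la1$, and so $m\la|J|^{1/2}$. By \eqref{bubble}, Cauchy--Schwarz and \eqref{mora},
\[
\sum_{I_j\subset J}|I_j|^{1/2}\la\int_J\sup_{M\geq4K}Ma_M(t)^4\,dt\la|J|^{1/2}.
\]
Therefore every block $J$ contains an interval $I_j$ with $|I_j|\geq\kappa|J|$, for some fixed $\kappa\leq1$ with $\kappa\ga1$.

Let $J_1$ be a block, made of $n_1$ intervals. Given $J_i$, remove its intervals of length at least $\kappa|J_i|/2$; there are at most $2/\kappa$ of them. Among the maximal blocks that remain, let $J_{i+1}$ be one with the largest number $n_{i+1}$ of intervals. Then
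\[
n_i+1\leq(3/\kappa)(n_{i+1}+1),\qquad|J_{i+1}|\leq|J_i|/2,
\]
where the second inequality holds because $J_{i+1}$ contains an interval of length at least $\kappa|J_{i+1}|$. If $J_k$ is the last nonempty block, then $n_1\leq(3/\kappa)^k$.

By \eqref{bubble}, applied to the longest interval of $J_i$, there are $t_i\in J_i$ and $M_i$ with $a_{M_i}(t_i)\ga1$ and $1\la M_i^2|J_i|\la1$. Each value $M_i$ occurs $\la1$ times. Lemma \ref{nested}, with $t_*\in J_k$, now shows that $k\la1$. Thus every block consists of at most $\exp(CA^C)$ intervals, and the proposition follows.
\end{proof}

This completes the proof of Theorem \ref{main}. We end with some consequences.

\begin{cor}\label{blow}
Let $d$ and $p$ be as in Theorem \ref{main}. If $T_+<\infty$, then $\sup_{0\leq t<T_+}\|u(t)\|_\hs=+\infty$. If moreover $u_0\in H^\infty$, then for $t$ close to $T_+$,
\[
\sup_{0\leq t'\leq t}\|u(t')\|_\hs\geq\begin{cases}|\log(T_+-t)|^c&\text{if }(d,p)\neq(3,2),\\[1mm](\log|\log(T_+-t)|)^c&\text{if }(d,p)=(3,2).\end{cases}
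\]
\end{cor}

\begin{proof}
The first statement is contained in Theorem \ref{main}. For the second, let $A=2+\sup_{[0,t]}\|u\|_\hs$. By Theorem \ref{local}, there is $t_+<T_+$ with $\|u\|_{S([t,t_+])}=\delta_0$, and $\|u\|_\hs\lesssim A$ on $I=[0,t_+]$. Lemma \ref{conc} gives $t''\in I$ and $M$ with $a_M(t'')\geq\eta_0$ and $T_+-t\ga M^{-2}$.

If $s\geq1$, use \eqref{source}. A source satisfies $\Lambda^{-1}\lesssim(M')^{-1}\|u_0\|_{\dot H^{s+1}}$, so $M\leq\exp(CA^C)\|u_0\|_{\dot H^{s+1}}$. If $s=1/2$, Proposition \ref{apriori} and Theorem \ref{local} ii) give
\[
M\la\|u(t'')\|_{\dot H^{s+1}}\leq\exp(\exp(CA^C))\|u_0\|_{\dot H^{s+1}}.
\]
In both cases we solve for $A$.
\end{proof}

The next corollary extends the nonexistence of travelling waves \cite{GS2}.

\begin{cor}
Under the hypotheses of Theorem \ref{main}, $\|u(t)\|_{L^{dp/2}}\to0$ as $t\to+\infty$. In particular, no nonzero solution has a forward orbit which is precompact in $\hs$ modulo translations and scaling.
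\end{cor}

\begin{proof}
Free waves with data in $\hs$ tend to $0$ in $L^{dp/2}$, by the dispersive estimate and density. Hence so does $u$. If the orbit is precompact modulo these symmetries, it follows that $\|u(t)\|_\hs\to0$. Since $\|u\|_{S([t,\infty))}\leq\delta_0$ for large $t$, Theorem \ref{local} ii), with $t_0\to\infty$, gives $u=0$.
\end{proof}

\begin{rem}
The proof used only that $F$ is the gradient of a real homogeneous polynomial which is invariant under $u\mapsto e^{i\theta}u$. It therefore applies to systems with any such potential of degree $p+2\geq4$, including potentials that change sign.
\end{rem}

\end{document}
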